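# Proof of a Bosonic Mott Insulator in Continuous Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hard-sphere bosons in a simple cubic optical lattice form a Mott insulator at zero temperature. All Bloch bands are retained, no pseudopotential is used, and the bounds are uniform in the volume. At unit filling the ground state has an energy gap, an exponentially decaying one-body density matrix and zero superfluid fraction whenever $V_0/E_{\rm r}\ge\frac14\ln^2(Cd/a)$. Here $V_0/E_{\rm r}$ is the lattice intensity in recoil units, $d$ is the lattice spacing, and the sphere diameter $a$ may be as large as any fixed fraction of $d$. For small spheres we obtain the Mott plateau at every integer filling, with asymptotically exact endpoints. A converse shows that the threshold for our bound on the density matrix is optimal up to the constant $C$.

PACS numbers: 67.85.Hj, 03.75.Hh

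---

Repulsive particles in a periodic potential can cease to flow when their number per unit cell is an integer. For bosons, the resulting Mott insulator [1] has been realized with atoms in optical lattices [2]. It is usually explained by reducing the gas to the Bose-Hubbard model [3], which discards the excited Bloch bands and replaces the interatomic potential by a contact term. Anderson has argued that the insulator does not survive without this reduction, because the true ground state keeps a small superfluid component [4]. Prokof'ev and Svistunov, in contrast, argued that a commensurate solid with gapped defects is not superfluid [5].

The evidence in three dimensions is numerical. Pilati and Troyer [6] simulated hard spheres in a simple cubic lattice and located the intensity at which the extrapolated condensate fraction vanishes. Later simulations treated one-dimensional geometries [7]. A simulation cannot exclude a superfluid component below its resolution, and Leggett's upper bound on the superfluid fraction [8] is small in a deep lattice but does not vanish. Proofs of a Mott phase exist for lattice models [9,10] and for the Gutzwiller functional [11]. In continuous space, localization has been proved for two wells holding many particles [12], and impenetrable bosons on a line reduce to free fermions [13]. We know of no proof for an extended continuum gas in more than one dimension.

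In this Letter we prove that the hard-sphere Hamiltonian of Ref. [6] has an insulating phase. The proof reaches down to exponentially small diameters, at the scale predicted by the Hubbard model. It also covers spheres much larger than the on-site orbital, for which the single-band mapping fails. We use a space-time cluster expansion of the kind developed for lattice systems by Kennedy and Tasaki and by Yarotsky [14]. Their theorems do not apply directly, since joining the cells and imposing hard cores change the domain of the energy form and are not relatively bounded perturbations. The new step is a decomposition of the continuum path integral (Lemmas 3 and 4) whose small parameter is the ratio of tunneling to interaction energy.

We set $\hbar^2/2m=d=1$, so that $E_{\rm r}=\pi^2$, and write $s=V_0/E_{\rm r}$. On a torus of integer side $L\ge3$ the Hamiltonian is

$$H=\sum_i h_i+\sum_{i<j}v^{\rm HS}(\mathbf r_i-\mathbf r_j),\qquad h=-\nabla^2+V(\mathbf r)-e_0,\tag{1}$$

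where $V=V_0\sum_{\alpha=1}^3\sin^2(\pi r_\alpha)$ and $e_0$ is chosen so that the spectrum of $h$ starts at zero. The hard core is a Dirichlet condition at distance $a$. The ground state of $h$ is $\Phi(\mathbf r)=\prod_\alpha\phi(r_\alpha)$, with $\phi$ positive, even, periodic and normalized by $\int_0^1\phi^2=1$. We define

$$J=\Big(\int_0^1\phi^{-2}\Big)^{-1},\qquad U=8\pi a\Big(\int_0^1\phi^4\Big)^3,\qquad \ell=\frac1{\pi s^{1/4}}.$$

These are a tunneling energy, an on-site energy and the oscillator length of a well.

Let $\chi_x$ be the indicator of the unit cube $Q_x$ centered at the lattice site $x$, and let $|x-y|$ be the nearest-neighbor graph distance. The one-body density matrix $\gamma$ has trace $N$. We write $E(N,\theta)$ for the ground-state energy when each particle acquires a phase $e^{i\theta}$ on crossing the plane $r_1=1/2$, and $E(N)=E(N,0)$.

**Theorem 1.** *Fix an integer $\nu\ge1$ and numbers $0<\eta<1/2$, $\kappa\ge3$ and $0<a_*<1$. There are constants $C_*,c_*>0$, depending only on these, with the following property. Suppose that $a\le a_*$, that*

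$$a\,e^{2\sqrt s}\ge C_*,\tag{2}$$

*and that one of two cases holds:*

*(I) $\nu=1$, in which case we put $u=\min(U,E_{\rm r})$;*

*(II) $a\le\ell/C_*$, in which case we put $u=U$.*

*Then the following hold for every $L\ge3$, with $N=\nu L^3$.*

*(a) For $(\nu-1+\eta)u\le\mu\le(\nu-\eta)u$, the operator $H-\mu\hat N$ has a unique ground state in Fock space. This state has $N$ particles and is separated from the rest of the spectrum by at least $c_*u$.*

*(b) In this state $\|\chi_x\gamma\chi_y\|\le e^{-\kappa|x-y|}$ for $x\ne y$, and $\|\gamma\|\le\nu+1$.*

*(c) For all real $\theta$, $\;|E(N,\theta)-E(N)|\le uL^3e^{-\kappa L}\theta^2$.*

By (a), the charge gap $E(N+1)+E(N-1)-2E(N)$ is at least $(1-2\eta)u$. By (b), the condensate fraction is at most $2/L^3$. By (c), the superfluid fraction $\lim_{\theta\to0}L^2[E(N,\theta)-E(N)]/(N\theta^2)$ is at most $uL^2e^{-\kappa L}$.

We show below that $U/J$ is comparable to $ae^{2\sqrt s}$. The scale in (2) therefore cannot be lowered, because of the following converse.

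**Theorem 2.** *There are constants $s_0$ and $C$ such that, if $s\ge s_0$ and $U\le J$, every ground state with $N=L^3$ satisfies*

$$\|\gamma\|\ge\tfrac12\big(L^{-1}+C\sqrt{U/J}\,\big)^{-3}.$$

To prove Theorem 1 it suffices to take a sequence of parameters with $ae^{2\sqrt s}\to\infty$, and with $a/\ell\to0$ in case (II). We show that the conclusions hold from some point on, with $c_*$ independent of the sequence. Along it $s\to\infty$. All limits along the sequence are uniform in $L$, $\mu$ and $\theta$.

We begin with a single particle. Let $D_x\subset Q_x$ be the open concentric cube of half-width $b=(1-a)/2$. Spheres centered in different $D_x$ cannot touch. With Neumann conditions on $Q_x$, the operator $h$ has ground state $\Phi$, energy zero and a gap $g$. With Dirichlet conditions on $D_x$, it has a ground state $\Phi_D$ of energy $\Gamma$.

We use two standard facts about the limit $s\to\infty$ with $b$ bounded away from zero. The first is the harmonic approximation [15]. It gives $g\sim2/\ell^2$, and after lengths are rescaled by $\ell$, the normalized functions $\Phi\chi_0$ and $\Phi_D$ converge to the same Gaussian, uniformly and in $L^2$. Hence $U\sim\sqrt{8/\pi}\,a/\ell^3$. The second concerns the lowest one-dimensional band $\epsilon(k)$, measured from its bottom. Its width is $W=\epsilon(\pi)\sim16\pi^{3/2}s^{3/4}e^{-2\sqrt s}$ [16].

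**Lemma 1.** *One has $\epsilon(k)\ge4J\sin^2(k/2)$ and $4J\le W\le32J$. Thus $U/J$ is comparable to $ae^{2\sqrt s}$ at large $s$. Along the sequence, $u/g\to0$ and $\Gamma/u\to0$.*

*Proof.* On $[0,1/2]$ the ratio $\phi''/\phi$ is increasing and $\phi'$ vanishes at both ends, so $\phi$ decreases. The function $-\phi'/\phi$ also vanishes at both ends. At its maximum its square equals $\phi''/\phi\le V_0$. Hence $|\phi'/\phi|\le\pi\sqrt s$.

A one-dimensional function $\phi f$ has energy $\int\phi^2|f'|^2/\int\phi^2|f|^2$ above the band bottom. If $f(r+1)=e^{ik}f(r)$, the Cauchy-Schwarz inequality gives

$$|e^{ik}-1|^2|f(r)|^2\le J^{-1}\int_0^1\phi^2|f'|^2 .$$

Integrating against $\phi^2$ proves the bound on $\epsilon(k)$.

Next put $S(b)=\int_0^b\phi^{-2}$ and take $f(r)=\int_{|r|}^b\phi^{-2}$ on $(-b,b)$. Then $\int\phi^2f'^2=2S(b)$. By monotonicity of $\phi$, we have $f\ge S(b)/2$ on $|r|\le b/2$, and the integral of $\phi^2$ over this interval is at least $b$. The one-dimensional Dirichlet energy therefore obeys

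$$\Gamma/3\le 8/[bS(b)].\tag{3}$$

The same trial function with $b=1/2$, where $S=1/(2J)$, gives $W\le32J$.

If $a\sqrt s\le1$ and $s\ge4$, the bound on $\phi'/\phi$ gives $S(1/2)-S(b)\le e^\pi S(b)$. Then $\Gamma=O(J)=o(u)$. If $a\sqrt s>1$, then $U\to\infty$, so $u\ge1$ eventually. Moreover $S(b)\ge(b/2)\phi(b/2)^{-2}\to\infty$, because $\phi$ decreases and $\phi^2$ concentrates at the origin. So (3) again gives $\Gamma=o(u)$. Finally, $u/g$ is $O(\ell^2)$ in case (I) and $O(a/\ell)$ in case (II). ∎

We next put several spheres in one cell. Let $\mathcal E_n$ be the lowest energy of $n$ spheres in $Q_0$ with Neumann conditions on the faces and no symmetry restriction. Thus $\mathcal E_0=\mathcal E_1=0$. Let $\mathcal E^D$ be the lowest energy of $\nu$ spheres in $D_0$ with Dirichlet conditions. Here and below we use that the bosonic and unrestricted ground-state energies coincide, since symmetrizing $|\Psi|^2$ does not raise the energy.

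**Lemma 2.** *For each fixed $n$,*

$$\mathcal E_n\ge\Big[\tbinom n2-o(1)\Big]u,\qquad \mathcal E^D\le\Big[\tbinom\nu2+o(1)\Big]u.\tag{4}$$

*Eventually, $\mathcal E_n\ge(2\nu+1)un$ for all $n\ge n_*:=4\nu+5$.*

*Proof.* The lower bound uses Dyson's radial estimate [17]. Since $\mathcal E_n$ increases with the diameter, we may replace $a$ by $au/U$ and assume $u=U$. Measure lengths in units of $\ell$. Then $a\to0$ by Lemma 1, the probability density $w=\Phi^2$ on the cell tends to a Gaussian $w_0$, and $U\sim8\pi a\int w_0^2$.

We may assume $\mathcal E_n=O(a)$. Write a minimizer as $f\prod_i\Phi(\mathbf r_i)$ with $f\ge0$. Then $\int f^2\,dw^{\otimes n}=1$ and $\mathcal E_n=\sum_i\int|\nabla_if|^2dw^{\otimes n}$. The gap $g$ forces $f\to1$ in $L^2(w^{\otimes n})$, and hence locally in $L^2$.

Fix $\rho,R>0$ and an index $i$. Freeze the other particles within distance $R$ of the origin, at mutual distances larger than $2\rho$. The balls $B_j$ of radius $\rho$ around them are disjoint. As a function of $\mathbf r_i$, $f$ vanishes within distance $a$ of $\mathbf r_j$. On a ray from $\mathbf r_j$, the Cauchy-Schwarz inequality therefore gives

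$$a f(t)^2\le\int_a^\rho|\partial_{t'}f|^2\,t'^2\,dt'\qquad(a<t\le\rho).$$

Consequently $\int_{B_j}|\nabla_if|^2w$ is at least $4\pi a\min_{B_j}w$ times the mean of $f^2$ over the shell $\rho/2<t<\rho$. Integrate over the frozen particles and sum over $j\ne i$ and over $i$. Take the limit along the sequence, then $\rho\to0$ and $R\to\infty$. The result is $\liminf\mathcal E_n/a\ge4\pi n(n-1)\int w_0^2$, which is the first bound in (4).

For $\nu=1$ the upper bound is the statement $\Gamma=o(u)$. Otherwise we are in case (II), and we use the trial state

$$\prod_i\Phi_D(\mathbf r_i)\prod_{i<j}f_{ij},\qquad f_{ij}=(1-a/|\mathbf r_i-\mathbf r_j|)_+ .$$

Its energy is $\nu\Gamma$ plus the ratio of the averages of $|\nabla\prod f_{ij}|^2$ and $\prod f_{ij}^2$, both taken with weight $\prod\Phi_D^2$. The denominator tends to one. In the numerator, $|\nabla_if_{ij}|^2/(4\pi a)$ is an approximate delta function, so each pair contributes at most $(8\pi\int w_0^2+o(1))a$. The cross terms are $O(a^2)$, since $\int|\nabla_if_{ij}|\,\Phi_D^2(\mathbf r_j)\,d\mathbf r_j=O(a)$ uniformly in $\mathbf r_i$.

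For $n\ge n_*$, every subset of $n_*$ particles carries energy at least $\mathcal E_{n_*}$. Averaging over subsets gives $\mathcal E_n/n\ge\mathcal E_{n_*}/n_*\ge(2\nu+2-o(1))u$. ∎

We now turn to the path integral over an imaginary time $\tau=\sigma/u$, where $\sigma$ is a constant fixed below. Call a path $\xi:[0,\tau]\to(\mathbb R/L\mathbb Z)^3$ *confined* if it stays in a single $D_x$, and *escaping* otherwise. An escaping path *marks* the site $y$ if $|\xi(t)-y|_\infty<1$ at some time.

Lift the path to $\mathbb R^3$. List the integers visited by its coordinate $\alpha$ in order, delete immediate repetitions, and call the length of the list $n_\alpha$. Put $m(\xi)=27(1+n_1+n_2+n_3)$ for an escaping path and $m(\xi)=0$ for a confined one. Between consecutive entries of the three lists, each coordinate stays in an interval $(k-1,k+1)$ with $k$ an integer. Hence $\xi$ marks at most $m(\xi)$ sites. Its net number of crossings of the plane $r_1=1/2$ is also at most $m(\xi)$ in modulus.

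With $dW$ the Brownian bridge measure for $\nabla^2$, define

$$K_z(\mathbf r,\mathbf r')=\int dW_{\mathbf r,\mathbf r'}(\xi)\;e^{-\int_0^\tau[V(\xi)-e_0]dt}\,z^{m(\xi)} .$$

We will use the following consequence of the Cauchy-Schwarz inequality. If three kernels satisfy $|K|\le\sqrt{K'K''}$ pointwise, with $K',K''\ge0$, then their operator norms satisfy $\|K\|^2\le\|K'\|\,\|K''\|$.

**Lemma 3.** *For fixed $z\ge1$ and $\sigma>0$, $\;\|K_z\|\le1+o(1)$.*

*Proof.* Multiplying the path weight of $K_1$ by $\Phi(\xi(\tau))/\Phi(\xi(0))$ gives the law $\mathbb P_{\mathbf r}$ of a diffusion. Its three coordinates are independent, each with generator $\phi^{-2}\partial\phi^2\partial$.

The positive Dirichlet eigenfunction $\psi$ of this generator on $(-b,b)$ has eigenvalue $-\Gamma/3$. It is even and $(\phi^2\psi')'<0$, so it is largest at zero. A coordinate started at an integer therefore stays within $b$ of it until time $\tau$ with probability at least $e^{-\tau\Gamma/3}\ge1-\tau\Gamma$. The strong Markov property gives $\mathbb P_{\mathbf r}(n_\alpha>j)\le(\tau\Gamma)^j$ for every starting point.

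Since $\tau\Gamma\to0$, eventually $\sup_{\mathbf r}\mathbb E_{\mathbf r}z^m\le z^{27}(1+2z^{27})^3$. The kernel $K_z$ is symmetric, because $m$ is invariant under time reversal. Schur's test with the function $\Phi$ shows that $\|K_z\|$ obeys the same bound. In particular $\|K_{z^2}\|$ stays bounded.

Let $h_{\rm N}$ be the direct sum of the Neumann operators on the $Q_x$, and $h_{\rm D}$ that of the Dirichlet operators on the $D_x$. Functions of $h_{\rm D}$ are set to zero outside the $D_x$. The ordering of the forms gives

$$(1+\tau h_{\rm D})^{-1}\le(1+\tau h)^{-1}\le(1+\tau h_{\rm N})^{-1}.$$

We have $\tau g\to\infty$, $\tau\Gamma\to0$ and $1-|\langle\Phi,\Phi_D\rangle|^2\le\Gamma/g\to0$. In each cell, both outer operators therefore approach the projector onto $\Phi$ in norm. So the first two operators differ by $o(1)$ in norm. Approximating $t\mapsto e^{1-1/t}$ uniformly on $[0,1]$ by polynomials gives $\|e^{-\tau h}-e^{-\tau h_{\rm D}}\|\to0$.

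This difference is the contribution of the escaping paths to $K_1=e^{-\tau h}$. Their contribution to $K_z$ is bounded pointwise by the geometric mean of this difference and $K_{z^2}$, so its norm tends to zero. The confined paths contribute $e^{-\tau h_{\rm D}}$, whose norm is at most one. ∎

Fock space is the tensor product of the Fock spaces of the cells. Put $\epsilon_D=\mathcal E^D-\mu\nu$ and

$$\mathcal T=\exp[-\tau(H-\mu\hat N-L^3\epsilon_D)],$$

extended by zero on configurations with overlapping spheres. By (4), $\epsilon_D<0$ eventually. The twist inserts a factor $e^{i\theta\times\text{net crossings}}$ for each path in the Feynman-Kac formula. This also defines $\mathcal T$ for complex $\theta$, and we allow $|{\rm Im}\,\theta|\le1$.

The $\nu$-particle Dirichlet ground state $\Omega_x$ in $D_x$ is unique, since the second eigenvalue is at least $g\gg\mathcal E^D$. We take it real and let $P_x$ project onto it. Write $P_A=\bigotimes_{x\in A}P_x$ and $\Omega=\bigotimes_x\Omega_x$.

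**Lemma 4.** *Given $0<\delta<1$, there is $\sigma\ge3$, depending only on $\delta,\nu,\eta$, such that eventually*

$$\mathcal T=\sum_A F_A\otimes P_{A^c},\qquad\|e^{\hat N_A}F_A\|\le\delta^{|A|}.\tag{5}$$

*The sum runs over sets of sites, and $F_\emptyset=1$. Each $F_A$ acts on the cells of $A$ and conserves their particle number $\hat N_A$. It is the tensor product of the operators belonging to the connected components of $A$.*

*Proof.* Sort the many-body paths by the set $I$ of marked sites. Four facts follow from the definition of marking.

- An escaping path marks a connected set, and it stays in the union $Q_I$ of the marked cells.
- If it touches a sphere confined to $D_y$, it marks $y$, because $b+a<1$.
- Two escaping spheres that touch mark a common site, because $a<1$.
- Spheres confined to different cells do not touch.

The Feynman-Kac formula therefore factorizes:

$$\mathcal T=\sum_I T_I\otimes\bigotimes_{x\notin I}t_x .$$

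Here $t_x=\exp[-\tau(H_{D_x}-\mu\hat N_x-\epsilon_D)]$ is the Dirichlet evolution in $D_x$. The operator $T_I$ collects the path configurations in $Q_I$ whose marked set is exactly $I$, and it includes the factor $e^{\tau\epsilon_D|I|}\le1$. It conserves the particle number and factorizes over the components of $I$.

Write $t_x=P_x+R_x$. The restriction on $\mu$ gives

$$\Big[u\tbinom n2-\mu n\Big]-\Big[u\tbinom\nu2-\mu\nu\Big]\ge\eta u|n-\nu| .$$

Lemma 2 then shows that, eventually, $\mathcal E_n-\mu n-\epsilon_D\ge\eta u|n-\nu|/2$ for all $n\ne\nu$. Dirichlet energies are at least the Neumann ones. In the sector $n=\nu$, the norm of $R_x$ is at most $e^{-\tau(g-\mathcal E^D)}\to0$. For $\sigma\eta\ge2$ we obtain $\|e^{\hat N_x}R_x\|\le e^{\nu+1-\sigma\eta/2}$. Fix $\sigma\ge3$ so large that this is at most $\delta/2$.

To bound $T_I$, work with $n$ labeled particles. For any $z\ge1$, the indicator that the marked set equals $I$ is at most $z^{-|I|}\prod_iz^{m(\xi_i)}$. The twist factors have modulus at most $\prod_ie^{m(\xi_i)}$. We apply the Cauchy-Schwarz inequality to the path integral, keeping the hard cores in one factor and the weights $z^m$ in the other. This gives the kernel bound

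$$e^n|T_I|\le z^{-|I|}\sqrt{\mathcal A\,\mathcal B},\qquad \mathcal A=e^{-\tau(H_{Q_I}-\mu_1n)},\qquad\mathcal B=\big(\tfrac12K_{(ez)^2}\big)^{\otimes n}.$$

Here $H_{Q_I}$ is the untwisted hard-sphere Hamiltonian with Dirichlet conditions on the boundary of $Q_I$, and $\mu_1=2\mu+(2+\ln2)/\tau\le(2\nu+1)u$.

Impose Neumann conditions on all cell faces and drop the hard cores between different cells. By Lemma 2,

$$H_{Q_I}-\mu_1n\ge|I|\inf_k(\mathcal E_k-\mu_1k)\ge-(2\nu+1)n_*u|I| .$$

Hence $\|\mathcal A\|\le e^{(2\nu+1)n_*\sigma|I|}$. Now choose $z=2\delta^{-1}e^{(2\nu+1)n_*\sigma/2}$, which is a constant. By Lemma 3, eventually $\|\mathcal B\|\le1$ for all $n$. Thus $\|e^{\hat N_I}T_I\|\le(\delta/2)^{|I|}$.

The operators $F_A=\sum_{I\subset A}T_I\otimes\bigotimes_{x\in A\setminus I}R_x$ have all the stated properties. ∎

We can now carry out the cluster expansion, following the scheme of Ref. [14]. Fix $\delta$ by

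$$64\,e^{9+\kappa}\delta^{1/5}=e^{-2\nu}/20.\tag{6}$$

Insert (5) into $Z_p=\langle\Omega,\mathcal T^p\Omega\rangle$. Each term is labeled by a subset $X$ of the space-time lattice with layers $t=1,\dots,p$. Its weight is

$$w(X)=\langle\Omega,G_X\Omega\rangle,\qquad G_X=\prod_{t=p}^{1}\big(F_{X_t}\otimes P_{X_t^c}\big),\qquad\|G_X\|\le\delta^{|X|}.$$

Every vertex outside $X$ carries a rank-one projector. Therefore $w$ is the product of the weights of the nearest-neighbor components of $X$.

We call connected sets polymers, and call two polymers incompatible if they overlap or are adjacent. Each vertex has at most eight neighbors, so it belongs to at most $64^k$ polymers of size $k$. By (6), every polymer $X$ satisfies

$$\sum_{X'\text{ incompatible with }X}|w(X')|e^{(1+\kappa)|X'|}\le|X| .$$

This is the hypothesis of the Kotecký-Preiss theorem [18], which gives the following. For every set $\mathcal W$ of vertices, $Z(\mathcal W)=\sum_{X\subset\mathcal W}w(X)$ is nonzero, and

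$$\ln Z(\mathcal W)=\sum_{\mathcal C\subset\mathcal W}\varphi(\mathcal C),\qquad\sum_{\mathcal C\ni v}|\varphi(\mathcal C)|e^{\kappa\|\mathcal C\|}\le1\tag{7}$$

for every vertex $v$. The sums run over clusters, which are sets of polymers connected by incompatibility. The symbol $\|\mathcal C\|$ denotes the total size of these polymers, and $\varphi(\mathcal C)$ is an analytic function of their weights only. In particular, removing $k$ vertices from $\mathcal W$ changes $Z$ by a factor of modulus at most $e^k$.

*Proof of Theorem 1(a).* We allow any real $\theta$, so that $\mathcal T$ is positive and compact. In this proof the constants in $O(\cdot)$ may depend on $L$ but not on $p$.

Let $Y$ be the union of the components of $X$ that meet the first or last layer. Let $\bar Y$ consist of $Y$, its neighbors and these two layers. Summing over the other components gives

$$\frac{\mathcal T^p}{Z_p}=\sum_YG_Y\frac{Z(\bar Y^c)}{Z_p},\qquad\Big|\frac{Z(\bar Y^c)}{Z_p}\Big|\le e^{2L^3+9|Y|}.\tag{8}$$

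Each component of $Y$ contains one of the $2L^3$ end vertices. Hence (6) gives $\sum_Y(\delta e^{9+\kappa})^{|Y|}\le2^{2L^3}$. The norms of the terms in (8) thus have a bounded sum, and those with $|Y|\ge p/4$ contribute $O(e^{-\kappa p/4})$.

Up to this error we may restrict the sum to $Y=Y_-\cup Y_+$, where $Y_-$ is attached to the first layer, $Y_+$ is attached to the last, and each has fewer than $p/4$ vertices. For large $p$ the middle layer is then empty, so $G_Y=G_{Y_+}|\Omega\rangle\langle\Omega|G_{Y_-}$.

By (7), the ratio $Z(\bar Y^c)/Z_p$ is a function of $Y_-$ times a function of $Y_+$, apart from the clusters that meet both parts of $\bar Y$. Such clusters cross the middle layer and have size at least $p/4$. They contribute a factor $1+O(e^{-\kappa p/4})$. Therefore

$$\mathcal T^p/Z_p=B_p+O(e^{-\kappa p/4})$$

in operator norm, where $B_p$ has rank at most one and norm $O(1)$.

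Let $\Lambda_0\ge\Lambda_1$ be the two largest eigenvalues of $\mathcal T$. Since $0<Z_p\le\Lambda_0^p$, we find $\Lambda_1^p=O(e^{-\kappa p/4})\Lambda_0^p$, and so $\Lambda_1\le e^{-\kappa/4}\Lambda_0$. The ground state $\Psi$ is therefore unique, and the gap is at least $\kappa u/(4\sigma)$. We take $c_*=\kappa/(4\sigma)$. Also $\Lambda_0^p=O(Z_p)$, which forces $\langle\Omega,\Psi\rangle\ne0$. Being nondegenerate, $\Psi$ has a definite particle number, and this must be $\nu L^3$. ∎

*Proof of Theorem 1(b).* Set $\theta=0$. For normalized orbitals $f_1$ in $Q_x$ and $f_2$ in $Q_y$, with $x\neq y$, let $O=\hat\psi^\dagger(f_1)\hat\psi(f_2)$. By (a),

$$\langle\Psi,O\Psi\rangle=\lim_{p\to\infty}\langle\Omega,\mathcal T^pO\,\mathcal T^p\Omega\rangle/Z_{2p}.$$

Let $Y_0=\{x,y\}\times\{p,p+1\}$. Let $Y$ be the union of the components of $X\cup Y_0$ that meet $Y_0$. Given $Y$, there are at most 16 choices of $X\cap Y$. The sum over the rest of $X$, divided by $Z_{2p}$, has modulus at most $e^{9|Y|}$.

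Since $\|Oe^{-\hat N_x-\hat N_y}\|\le1$, Eq. (5) bounds the weight of $X\cap Y$, with $O$ inserted, by $e^{2\nu}\delta^{|X\cap Y|}$. This weight vanishes in two situations:

- If $X\cap Y$ is empty, it equals $\langle\Omega,O\Omega\rangle=0$.
- If $Y$ is disconnected, it factorizes. Each factor contains a single field operator among number-conserving operators, and is therefore zero.

The remaining sets $Y$ are connected, have size $k\ge|x-y|$, and satisfy $|X\cap Y|\ge\max(1,k-4)\ge k/5$. By (6),

$$|\langle\Psi,O\Psi\rangle|\le16e^{2\nu}\sum_{k\ge|x-y|}\big(64e^9\delta^{1/5}\big)^k\le e^{-\kappa|x-y|}.$$

Uniqueness and lattice translation invariance give ${\rm Tr}\,\chi_x\gamma=\nu$. Schur's test for the blocks $\chi_x\gamma\chi_y$ then yields $\|\gamma\|\le\nu+\coth^3(\kappa/2)-1\le\nu+1$. ∎

*Proof of Theorem 1(c).* A polymer $X$ with fewer than $L$ vertices avoids some layer of cells $x_1=j$ at all times. No path contributing to $w(X)$ enters that layer. The net number of crossings of $r_1=1/2$ is then the change of the particle number $\hat N_\Sigma$ in the slab between this plane and that layer.

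The twist thus acts on each factor of $G_X$ as conjugation by $e^{i\theta\hat N_\Sigma}$. Since $\Omega$ is an eigenvector of $\hat N_\Sigma$, the weight $w(X)$ does not depend on $\theta$. By (7), the function

$$d_p(\theta)=p^{-1}[\ln Z_p(\theta)-\ln Z_p(0)]$$

receives contributions only from clusters of size at least $L$. It is analytic for $|{\rm Im}\,\theta|<1$ and bounded there by $2L^3e^{-\kappa L}$. It vanishes at zero, and time reversal of the paths shows that it is even.

Schwarz's lemma gives $|d_p(\theta)|\le2L^3e^{-\kappa L}|\theta|^2$ in the unit disk. For real $|\theta|\ge1$ the same bound is immediate. For real $\theta$, the proof of (a) gives $d_p(\theta)\to-\tau[E(N,\theta)-E(N)]$. Since $2/\tau\le u$, the claim follows. ∎

*Proof of Theorem 2.* We add particles one at a time, using a nearest-neighbor trial function of Dyson's type [17]. Let $\Psi_n$ be a real ground state of $n<L^3$ spheres. For $n+1$ spheres take $\Psi_n\Phi(\mathbf r)f$, where

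$$f=\min\Big\{1,\ \min_j\big(|\mathbf r-\mathbf r_j|/a-1\big)_+\Big\}.$$

With weight $\Psi_n^2\Phi^2/L^3$, the probability that $\mathbf r$ lies within $2a$ of another particle is at most $q=(32\pi/3)a^3\|\Phi\|_\infty^2=O(a^2U)$. For large $s$ and $U\le J$ this is below $1/2$. Outside that event $f=1$. On it, the squared gradient of $f$ in all coordinates is at most $2/a^2$. Hence

$$E(n+1)-E(n)\le\frac{2q}{a^2(1-q)}\le C_1U .$$

Summing over $n$ gives ${\rm Tr}\,h\gamma\le C_1UL^3$. At least $L^3/2$ particles therefore occupy levels of $h$ with energy at most $2C_1U$.

For large $s$ we have $2C_1U<g$. The higher bands lie above $g$ by comparison with the Neumann problem, so these levels belong to the lowest band. Lemma 1 gives $\epsilon(k)\ge4Jk^2/\pi^2$ for $|k|\le\pi$. The number of such levels is then at most $\big(1+L\sqrt{C_1U/2J}\,\big)^3$, and one of them has the claimed occupation. ∎

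We now compare these results with the phase diagram of Ref. [6]. Let $V_0^{\rm c}$ be the supremum of the intensities at which a condensate survives in the thermodynamic limit at unit filling. Restoring units, Theorem 1 gives

$$V_0^{\rm c}/E_{\rm r}\le\tfrac14\ln^2(C_*d/a)\qquad(0<a\le a_*d).\tag{9}$$

The Bose-Hubbard model with deep-lattice parameters predicts equality in (9), with $C_*$ replaced by $(\sqrt2/\pi)(U/J)_{\rm c}$ [19]. Equation (9) proves this law as an upper bound for the continuum gas, up to the constant inside the logarithm. Conversely, Theorem 2 shows that the bound $\|\gamma\|\le2$ fails in large boxes once $a/d$ falls below a small multiple of $e^{-2\sqrt s}$.

In case (II) we can apply Theorem 1 to the fillings $\nu\pm1$ as well, using $H\ge0$ in place of the lower filling when $\nu=1$. The plateau at filling $\nu$ then begins within $\eta U$ of $(\nu-1)U$ and ends within $\eta U$ of $\nu U$. The Mott staircase thus follows from the continuum Hamiltonian with asymptotically exact steps. Case (I) includes $a\gg\ell$, where $U$ exceeds the band spacing and a single band is insufficient.

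On the condensed side, a recent preprint [20] states that hard-sphere ground states on a torus, without external potential, have a positive condensate fraction in the thermodynamic limit at every sufficiently small fixed gas parameter. Granting that result, a gas with small fixed $a/d$ is condensed at $V_0=0$ and is a Mott insulator at large $V_0$, so it undergoes a quantum phase transition. Nothing else in this Letter depends on Ref. [20].

Several questions remain open. We have not evaluated $C_*$, and the present proof would give a value far too large to test the estimate $V_0^{\rm c}=3.95(10)E_{\rm r}$ obtained in Ref. [6] for $a=0.3d$. Theorem 2 shows that a single orbital holds of order $(J/U)^{3/2}$ particles or more in a large box. It does not prove long-range order, so it gives no lower bound on $V_0^{\rm c}$. The inverse-power potentials of Ref. [6] are not covered, because Lemma 4 uses the finite range of the interaction.

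For bosons pinned by an optical lattice, Theorem 1 settles the question raised by Anderson [4]. The ground state is unique and can be chosen nonnegative, it includes all bands and all particle exchanges, and its superfluid fraction is exactly zero in the thermodynamic limit. A proof of the same statement for a crystal that forms spontaneously, such as solid helium, would also have to control gapless phonons.

---

[1] M. P. A. Fisher, P. B. Weichman, G. Grinstein, and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[2] M. Greiner *et al.*, Nature **415**, 39 (2002).

[3] D. Jaksch *et al.*, Phys. Rev. Lett. **81**, 3108 (1998).

[4] P. W. Anderson, Science **324**, 631 (2009); arXiv:1102.4797.

[5] N. Prokof'ev and B. Svistunov, Phys. Rev. Lett. **94**, 155302 (2005).

[6] S. Pilati and M. Troyer, Phys. Rev. Lett. **108**, 155301 (2012); arXiv:1108.1408.

[7] C. Carbonell-Coronado, F. De Soto, and M. C. Gordillo, arXiv:1402.6925; G. Boéris *et al.*, arXiv:1509.04742.

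[8] A. J. Leggett, Phys. Rev. Lett. **25**, 1543 (1970).

[9] C. Borgs, R. Kotecký, and D. Ueltschi, Commun. Math. Phys. **181**, 409 (1996); N. Datta, R. Fernández, and J. Fröhlich, J. Stat. Phys. **84**, 455 (1996); R. Fernández, J. Fröhlich, and D. Ueltschi, Commun. Math. Phys. **266**, 777 (2006).

[10] M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej, and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

[11] S. Farhat, M. Lemm, D. Périce, and S. Petrat, arXiv:2612.31448.

[12] N. Rougerie and D. Spehner, arXiv:1612.05758; A. Olgiati, N. Rougerie, and D. Spehner, arXiv:2101.08690.

[13] M. Girardeau, J. Math. Phys. **1**, 516 (1960).

[14] T. Kennedy and H. Tasaki, Commun. Math. Phys. **147**, 431 (1992); D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006).

[15] B. Simon, Ann. Inst. H. Poincaré A **38**, 295 (1983).

[16] NIST Digital Library of Mathematical Functions, Eq. 28.8.2, with Mathieu parameter $q=s/4$.

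[17] F. J. Dyson, Phys. Rev. **106**, 20 (1957). For external potentials see E. H. Lieb, R. Seiringer, and J. Yngvason, Phys. Rev. A **61**, 043602 (2000).

[18] R. Kotecký and D. Preiss, Commun. Math. Phys. **103**, 491 (1986).

[19] W. Zwerger, J. Opt. B **5**, S9 (2003); I. Bloch, J. Dalibard, and W. Zwerger, Rev. Mod. Phys. **80**, 885 (2008).

[20] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint dated 24 September 2026, github.com/openai/math.
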